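\documentclass[12pt]{article}

\usepackage{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}
\usepackage{tikz}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ind}{index}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\title{A short proof that all large dilations have\\ unimodular triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A triangulation of a $d$-dimensional polytope in $\R^d$ is unimodular if its vertices lie in $\Z^d$ and its $d$-simplices have volume $1/d!$. Strengthening a theorem of Knudsen, Mumford, and Waterman, Liu showed that if $P$ is an integral polytope, then $cP$ has a unimodular triangulation for all sufficiently large integers $c$. We give a short, self-contained proof built from stellar subdivisions of simplicial cones. It also yields regular triangulations, and a threshold for $c$ that is polynomial in the volume of $P$ when $d$ is fixed.
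\end{abstract}

\section{Introduction}

Which polytopes have unimodular triangulations is a basic question in toric geometry and in the combinatorics of lattice points; see the monograph of Haase, Paffenholz, Piechnik, and Santos \cite{HPPS}. This paper gives a short proof of one of the few existence theorems that apply to all integral polytopes.

A polytope $P \subset \R^d$ is \emph{integral} if its vertices lie in $\Z^d$. After passing to its affine hull and discarding the case of a point, we may assume that $\dim P = d \ge 1$. A triangulation of $P$ is \emph{unimodular} if its vertices lie in $\Z^d$ and each $d$-simplex has volume $1/d!$. From dimension three on, such a triangulation need not exist. Knudsen, Mumford, and Waterman showed that dilating removes the obstruction.

\begin{thm}[\cite{KKMS}, 1973] \label{thm:KMW}
If $P$ is an integral polytope, then $cP$ has a unimodular triangulation for some positive integer $c$.
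\end{thm}

This is the combinatorial core of semistable reduction over a curve. Adiprasito, Liu, and Temkin \cite{ALT} extended it to maps of polytopal complexes, proving a conjecture of Abramovich and Karu \cite{AK}.

Theorem~\ref{thm:KMW} says little about which factors $c$ work. Santos and Ziegler \cite{SZ} showed that for $d=3$ every $c \ge 6$ does. In general dimension, Liu proved the following.

\begin{thm}[\cite{Liu}, 2021] \label{thm:main}
If $P$ is an integral polytope, then $cP$ has a unimodular triangulation for every sufficiently large integer $c$.
\end{thm}

Liu's proof, the only one we know of, develops a theory of canonical mixed subdivisions and shows that six families of subdivision rules form a confluent rewriting system. Ours consists of two short propositions on stellar subdivisions and a descent argument. It does not assume Theorem~\ref{thm:KMW} or any result of \cite{ALT} or \cite{Liu}. With a little extra bookkeeping it gives more.

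\begin{thm} \label{thm:effective}
Let $P \subset \R^d$ be a $d$-dimensional integral polytope of volume $V/d!$, and let $N = \lceil (2d+4) \ln V \rceil$. Then $cP$ has a regular unimodular triangulation for every integer $c > (4d+3)^{2N}$.
\end{thm}

For fixed $d$ this threshold is polynomial in $V$. The bound in \cite{HPPS} for a single dilation factor is doubly exponential in $V$. Liu anticipated a doubly exponential threshold, and stated regularity without proof. Von Thaden \cite{vT} proved a polynomial bound for the analogous problem on cones and asked for a counterpart for polytopes.

Here is an outline of the proof. As in \cite{Liu}, we look for coprime $a_1, a_2$ such that $a_1P$ and $a_2P$ can be subdivided together. For us this means that their Cayley polytope has a unimodular triangulation. Starting from any triangulation, we replace $a = (a_1,a_2)$ by $aM$, where $M \in \mathrm{GL}_2(\Z)$ has all entries at least $2d$, and show that the largest volume of a simplex can be lowered. The cone over the new Cayley polytope is a linear slice of the old cone times an orthant. We do all the subdividing in this product, and slice at the end.

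Several ingredients come from earlier work. Lowering volumes with box points goes back to \cite{KKMS}. Cayley polytopes are used for this purpose in \cite{HPPS}, and integer matrices act on them in \cite{ALT}. The two steps in Section~\ref{sec:moving} are conical forms of the concentric subdivisions and the $\kappa_{T,x}$ subdivisions in \cite[Section~4]{Liu}. The edge subdivisions in Section~\ref{sec:slicing} play the part of Liu's $\gamma_T$. Their use to give a linear function constant sign on every cone is familiar from toric geometry \cite{DP}.

The simplification has three sources.
\begin{itemize}
\item Before slicing, every cone is simplicial and every operation is a stellar subdivision. Compatibility along faces is therefore automatic.
\item An invertible matrix with large entries preserves coprimality and leaves room for every box point. Liu dilates the two polytopes separately, which amounts to a diagonal $M$, and must then avoid mixed cells that no such dilation can repair.
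\item Our index-lowering operation inserts vectors only in the relative interior of one cone. So we can treat cones one at a time, with arbitrary box points and a single matrix $M$.
\end{itemize}

We do not settle whether the threshold can be made to depend on $d$ alone, as it can for unimodular covers \cite{BG}.

Section~\ref{sec:prelim} recalls stellar subdivisions. Section~\ref{sec:Cayley} introduces Cayley cones and shows how to slice, and Section~\ref{sec:box} constructs the index-lowering operation. Section~\ref{sec:main} combines the two.

\section{Preliminaries} \label{sec:prelim}

\subsection{Cones and triangulations}

We describe simplicial cones by their generators. A \emph{cell} is a linearly independent subset $\rho$ of $\Z^n$, and $\cone(\rho)$ is the set of its nonnegative linear combinations. A \emph{triangulation} of a set $K \subset \R^n$ is a finite family $\Sigma$ of cells, closed under taking subsets, such that the relative interiors of their cones partition $K$. The elements of the cells are the \emph{generators} of $\Sigma$.

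Thus each $z \in K$ is a combination, with strictly positive coefficients, of the elements of exactly one cell of $\Sigma$. This cell is the \emph{carrier} of $z$. For $\rho \in \Sigma$, we have $z \in \cone(\rho)$ if and only if $\rho$ contains the carrier of $z$.

The \emph{index} of a cell $\rho$ is the number of points of $\Z^n$ of the form
\begin{equation} \label{eq:box}
x = \sum_{w \in \rho} x_w w, \qquad 0 \le x_w < 1.
\end{equation}
It equals the absolute value of the determinant of $\rho$ in a basis of the lattice $\operatorname{span}(\rho) \cap \Z^n$. By definition, a subset of $\rho$ has index at most $\ind(\rho)$.

\subsection{Stellar subdivisions}

Write $\rho[w \to z]$ for $(\rho \setminus \{w\}) \cup \{z\}$. Let $\Sigma$ be a triangulation of $K$, and let $z = \sum_{w \in \tau} z_w w$ be a nonzero integral vector in $K$ with carrier $\tau$. The \emph{stellar subdivision at $z$} replaces each maximal cell $\rho \supseteq \tau$ by the cells $\rho[w \to z]$, $w \in \tau$, and keeps the other maximal cells. The result is a triangulation of $K$ refining $\Sigma$. The cells that disappear are exactly those containing $\tau$, and every new cell contains $z$. By linearity of the determinant,
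\begin{equation} \label{eq:index}
\ind(\rho[w \to z]) = z_w \ind(\rho).
\end{equation}
Below, ``subdivide at $z$'' always refers to this operation.

\section{Cayley cones} \label{sec:Cayley}

\subsection{The cone $C(a)$}

Fix a $d$-dimensional integral polytope $P \subset \R^d$. We write $e_1, e_2, \dots$ for standard basis vectors, and read inequalities between vectors coordinatewise. For a row vector $a = (a_1,\dots,a_k)$ of positive integers, define the \emph{Cayley cone}
\[
C(a) := \{ (y,t) \in \R^d \times \R^k : t \ge 0,\ y \in (a_1t_1 + \dots + a_kt_k)P \}.
\]
It is the cone over the Cayley polytope $\conv \bigcup_i (a_iP \times \{e_i\})$.

Call a triangulation of $C(a)$ \emph{graded} if every generator has the form $(y,e_i)$. We obtain one by triangulating the Cayley polytope using only its vertices. Let $m(a)$ be the least integer $m$ such that $C(a)$ has a graded triangulation with all indices at most $m$. When $a$ has the single entry $c$, graded triangulations correspond to integral triangulations of $cP$, and the index of a maximal cell is $d!$ times the volume of the corresponding simplex. Hence
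\begin{equation} \label{eq:goal}
cP \text{ has a unimodular triangulation} \iff m(c) = 1.
\end{equation}

\subsection{The cone $C(aM)$ as a slice} \label{sec:K}

Let $M$ be a $k \times l$ matrix of positive integers. Set
\[
K := C(a) \times \R^l_{\ge 0}, \qquad \delta(y,t,s) := t - Ms \in \R^k,
\]
where $(y,t,s)$ denotes a point of $\R^d \times \R^k \times \R^l$. The map $(y,t,s) \mapsto (y,s)$ identifies $\ker \delta$ with $\R^{d+l}$, the integral points of $\ker\delta$ with $\Z^{d+l}$, and
\[
K \cap \ker \delta \quad \text{with} \quad C(aM).
\]
We single out two kinds of integral vectors $z = (y,t,s)$ in $K$.
\begin{itemize}
\item A \emph{direction of color $i$} has $t = e_i$ and $s = 0$, so that $\delta(z) = e_i$.
\item An \emph{anchor} has $s = e_j$ for some $j$, and $\delta(z) \le 0$.
\end{itemize}
A triangulation of $K$ is \emph{admissible} if each generator is a direction or an anchor.

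The vectors $p_j := (0,0,e_j)$ are anchors, since $\delta_i(p_j) = -M_{ij}$. Let $E := \{p_1,\dots,p_l\}$. Choose a graded triangulation $\Delta$ of $C(a) = C(a) \times \{0\}$ that attains $m(a)$. The sets $\sigma \cup E$, with $\sigma$ maximal in $\Delta$, are the maximal cells of an admissible triangulation $\Sigma_0$ of $K$, and
\begin{equation} \label{eq:join}
\ind(\sigma \cup E) = \ind(\sigma) \le m(a).
\end{equation}

\subsection{Slicing} \label{sec:slicing}

Call a cell \emph{relevant} if its cone contains a point at which $\delta_1, \dots, \delta_k$ are all strictly negative.

\begin{prop} \label{prop:slice}
If $K$ has an admissible triangulation $\Sigma$ in which every relevant maximal cell has index at most $m$, then $m(aM) \le m$.
\end{prop}

\begin{proof}
Let $v$ be a generator that is a direction, of color $i$, and suppose $\{p,v\}$ is a cell with $\delta_i(p) < 0$. Then $p$ is an anchor, and so is $p+v$. Subdivide at $p+v$. This preserves admissibility, and by \eqref{eq:index} each new maximal cell has the index of the cell it came from. Among the generators that share a cell with $v$, the only change is that $p$ is replaced by $p+v$, and $\delta_i(p+v) = \delta_i(p)+1$. So after finitely many such subdivisions, $\delta_i \ge 0$ on every cell containing $v$. This remains true under further refinement, because a later cell containing $v$ lies in the cone of an earlier cell containing $v$. Treat all the directions in turn, noting that no new ones appear, and call the result $\Sigma'$.

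Let $\rho \in \Sigma'$. If $\rho$ contains a direction of color $i$, then $\delta_i \ge 0$ on $\rho$. Otherwise $\delta_i \le 0$ on $\rho$, by admissibility. Hence $\cone(\rho) \cap \ker\delta = \cone(\rho \cap \ker \delta)$, and the cells of $\Sigma'$ lying in $\ker\delta$ triangulate $C(aM)$. Their elements are anchors, so this triangulation is graded.

It remains to bound the index of such a cell $\tau$. Take a point $z$ with carrier $\tau$. For $\varepsilon > 0$ we have $z + \varepsilon p_1 \in K$ and $\delta_i(z+\varepsilon p_1) = -\varepsilon M_{i1} < 0$ for all $i$. The cone of some maximal $\rho \in \Sigma'$ contains $z + \varepsilon p_1$ for arbitrarily small $\varepsilon>0$. It then contains $z$, so $\tau \subseteq \rho$. Moreover $\rho$ is relevant, and so is the maximal cell of $\Sigma$ that it came from. Therefore $\ind(\tau) \le \ind(\rho) \le m$.
\end{proof}

\section{Box points and index-lowering} \label{sec:box}

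\subsection{Box points}

A \emph{box point} of a cell $\rho$ is a nonzero integral vector $x$ of the form \eqref{eq:box}. One exists exactly when $\ind(\rho) > 1$. Its \emph{support} is $\tau := \{ w \in \rho : x_w > 0 \}$. In this section we fix $x$, its support $\tau$, and an element $v \in \tau$, and we put
\[
\theta(x,v) := \max \Bigl( 1 - x_v,\ \max_{w \in \tau} x_w \Bigr) < 1.
\]

\subsection{Moving a generator} \label{sec:moving}

The next proposition pushes a generator $p$ into the cone of $\{p\} \cup \tau$, leaving only cells of smaller index behind it.

\begin{prop} \label{prop:move}
Let $\Sigma$ be a triangulation with a cell $\{p\} \cup \tau$, where $p \notin \tau$. Let $h \ge 0$ be an integer, and let $q := p + 2x + hv$. There is a sequence of stellar subdivisions, at the vectors
\begin{equation} \label{eq:vectors}
p + x + rv \quad \text{and} \quad p + 2x + rv \qquad (r = 0, \dots, h),
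\end{equation}
with the following effect.
\begin{enumerate}[label=(\alph*)]
\item Each maximal cell $\rho \supseteq \{p\} \cup \tau$ of $\Sigma$ is divided into the cell $\rho[p \to q]$, of the same index, and cells of index at most $\theta(x,v) \ind(\rho)$.
\item Each cell of $\Sigma$ that does not contain $\{p\} \cup \tau$ survives.
\end{enumerate}
\end{prop}

\begin{proof}
We use two kinds of step. Each starts from a cell $\{u\} \cup \tau$, $u \notin \tau$, of the current triangulation. Each divides every maximal cell $\rho \supseteq \{u\} \cup \tau$ into one cell $\rho[u \to u']$ of the same index and cells of index at most $\theta(x,v)\ind(\rho)$.

\emph{The $x$-step}, with $u' = u+x$. Subdivide at $u + x$. Its coefficient on $u$ is $1$, and its coefficient on $w \in \tau$ is $x_w$, so \eqref{eq:index} gives the stated effect.

\emph{The $v$-step}, with $u' = u+v$. First subdivide at $u+v$. This divides $\rho$ into $\rho[u \to u+v]$ and $\rho[v \to u+v]$, both of index $\ind(\rho)$. Then subdivide at
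\[
u + x = (1-x_v)\,u + x_v\,(u+v) + \sum_{w \in \tau \setminus \{v\}} x_w w.
\]
The carrier of this vector is contained in the second of the two cells and not in the first. All its coefficients are at most $\theta(x,v)$, so \eqref{eq:index} again gives the stated effect.

After either step $\{u'\} \cup \tau$ is a cell, so we can continue from $u'$. Starting from $p$, make one $x$-step, then $h$ $v$-steps, then one more $x$-step. We arrive at $q$, which proves (a), and the vectors used are those in \eqref{eq:vectors}. Each of them has carrier $\{p\} \cup \tau$ in the original triangulation $\Sigma$. So none lies in the cone of a cell of $\Sigma$ that does not contain $\{p\} \cup \tau$, which proves (b).
\end{proof}

\begin{exam} \label{exam}
Let $P = [0,2]$, $a = (1)$, and $M = (3)$. Then $K$ is the cone of a single cell of index $2$, with elements $p = (0,0,1)$, $v = (0,1,0)$, and $w = (2,1,0)$. Figure~\ref{fig} shows Proposition~\ref{prop:move} for $x = (v+w)/2$ and $h=1$. The only maximal cell that still has index $2$ is $\{q,v,w\}$, and it is not relevant. The slice $\delta = 0$ is $3P$, cut into six unit segments.
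\end{exam}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.05]
\fill[black!15] (2,3) -- (2,4) -- (4,4) -- cycle;
\draw (0,4) -- (0,0) -- (8,4);
\draw (0,0) -- (1,1) -- (1,2) -- cycle;
\draw (1,1) -- (2,2) -- (1,2) -- (2,3);
\draw (1,1) -- (7,4);
\draw (2,2) -- (6,4);
\draw (1,4) -- (1,2) -- (5,4);
\draw (2,4) -- (2,3) -- (4,4);
\draw[dashed] (-0.4,3) -- (7.2,3) node[right] {$\delta = 0$};
\foreach \i/\j in {0/0,1/1,1/2,2/2,2/3} \fill (\i,\j) circle (2pt);
\node[left] at (0,0) {$p$};
\node[above left] at (2,3) {$q$};
\end{tikzpicture}
\caption{The section $s=1$ of $K$ in Example~\ref{exam}, in coordinates $(y,t)$. The generators $v$ and $w$ lie at infinity. The cell $\{q,v,w\}$ is shaded.}
\label{fig}
\end{figure}

\section{Main proof} \label{sec:main}

Theorem~\ref{thm:main} will follow from this statement.

\begin{thm} \label{thm:descent}
Let $a$ be a row vector of $k$ positive integers, and let $M$ be a $k \times l$ matrix of positive integers.
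\begin{enumerate}[label=(\alph*)]
\item We have $m(aM) \le m(a)$.
\item If $m(a) > 1$ and all entries of $M$ are at least $2d$, then $m(aM) < m(a)$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:descent}]
Among all pairs $a = (a_1,a_2)$ of coprime positive integers, choose one that minimizes $m(a)$. The matrix
\begin{equation} \label{eq:M}
M = \begin{pmatrix} 2d & 2d+1 \\ 2d+1 & 2d+2 \end{pmatrix}
\end{equation}
has determinant $-1$, so $aM$ is again a coprime pair. By (b) and minimality, $m(a) = 1$. Every integer $c > a_1a_2$ can be written as $a_1r_1 + a_2r_2$ with $r_1, r_2$ positive integers. Part (a), applied to the column $(r_1,r_2)^{\mathsf T}$, gives $m(c) = 1$. Now apply \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:descent}} \label{sec:descent}

We use the notation of Section~\ref{sec:K}. The plan for (b) is to take a cell of largest index and push all its anchors onto one hyperplane $\delta_i = 0$, after which it is no longer relevant.

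\begin{proof}
Part (a) follows from \eqref{eq:join} and Proposition~\ref{prop:slice}, applied to $\Sigma_0$.

For (b), call a maximal cell \emph{bad} if it is relevant and has index $m(a)$. Consider admissible triangulations $\Sigma$ of $K$ in which all indices are at most $m(a)$ and every bad cell belongs to $\Sigma_0$. One example is $\Sigma_0$ itself. We show that if $\Sigma$ has a bad cell, then there is another such triangulation with fewer bad cells. Eventually none remains, and Proposition~\ref{prop:slice} gives $m(aM) < m(a)$.

Let $\sigma \cup E$ be a bad cell of $\Sigma$. Since $\ind(\sigma) > 1$, we can choose a box point $x$ of $\sigma$, with support $\tau$, and a direction $v \in \tau$. Let $i$ be the color of $v$. Each coordinate of $\delta(x)$ is an integer, and is the sum of the $x_w$ over the elements $w \in \sigma$ of one color. There are at most $d+1$ such elements, since they are linearly independent and lie in a space of dimension $d+1$. So each coordinate of $\delta(x)$ lies between $0$ and $d$. For $j = 1, \dots, l$, put
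\[
h_j := M_{ij} - 2\delta_i(x), \qquad q_j := p_j + 2x + h_j v.
\]
Because all entries of $M$ are at least $2d$, we have
\[
h_j \ge 0, \qquad \delta(q_j) \le 0, \qquad \delta_i(q_j) = 0.
\]

For $j = 1, \dots, l$ in turn, apply Proposition~\ref{prop:move} with $p = p_j$ and $h = h_j$. This is possible because the cell $\{p_j\} \cup \tau$ survives the earlier applications. Each vector $z$ inserted in the $j$-th application has $s = e_j$ and $\delta(z) \le \delta(q_j) \le 0$, so it is an anchor. Hence the new triangulation is admissible.

No index has increased, so each bad cell of the new triangulation comes from a bad cell $\sigma' \cup E$ of $\Sigma$. If $\tau \not\subseteq \sigma'$, that cell has not been subdivided. If $\tau \subseteq \sigma'$, it has been divided into cells of index at most $\theta(x,v)\,m(a)$ and the single cell
\[
\sigma' \cup \{q_1,\dots,q_l\}.
\]
On this last cell $\delta_i \ge 0$, so it is not relevant. Thus the new bad cells are exactly the old ones that do not contain $\tau$, and $\sigma \cup E$ is not among them.
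\end{proof}

This completes the proof of Theorem~\ref{thm:main}. Like the proof in \cite{Liu}, it applies equally to a finite complex of integral polytopes in $\R^d$. One takes $C(a)$ to be the union of the Cayley cones of the polytopes, and requires a graded triangulation to restrict to a triangulation of each of them.

\subsection{Proof of Theorem~\ref{thm:effective}}

Call a triangulation \emph{regular} if its generators can be given real heights $\omega$ so that, for each cell $\rho$, some linear function $\lambda_\rho$ equals $\omega$ on $\rho$ and is smaller than $\omega$ at every other generator. It suffices to check this for maximal cells, since perturbing $\lambda_\rho$ gives functions for the subsets of $\rho$. For graded triangulations of $C(c)$, this is the usual notion of a regular triangulation of $cP$.

\begin{proof}
We first check that our three operations preserve regularity. To pass from $\Delta$ to $\Sigma_0$, give each $p_j$ height $0$. To pass to the cells in $\ker\delta$, keep the same heights and functions. For a stellar subdivision at $z = \sum z_w w$, give $z$ the height $\sum z_w \omega(w) - \varepsilon$, with $\varepsilon > 0$ small. Surviving maximal cells keep their functions. For $\rho[w \to z]$, lower the value of $\lambda_\rho$ at $w$ by $\varepsilon/z_w$ and keep its other values on $\rho$. Every polytope has a regular triangulation using only its vertices. So we may redefine $m(a)$ using only regular graded triangulations, and Theorem~\ref{thm:descent} still holds.

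Next we choose the box points more carefully. Let $k = 2$, so that a maximal cell $\sigma$ of $\Delta$ has $n = d+2$ elements, and put $\theta_0 := 1 - \frac{1}{2n}$. We claim that if $\ind(\sigma) > 1$, then $x$ and $v$ can be chosen with $\theta(x,v) \le \theta_0$.

The box points of $\sigma$, together with $0$, form a group $G$ under addition of coefficients modulo $1$. Each coefficient $x_w$ is a homomorphism $G \to \R/\Z$, so it takes the values $0, \frac1g, \dots, \frac{g-1}{g}$ equally often, for some $g$. Fewer than $g/(2n)$ of these values exceed $\theta_0$. Summing over $w$, fewer than $|G|/2$ elements of $G$ have a coefficient exceeding $\theta_0$. As $|G| \ge 2$, at least two elements have no such coefficient, and we take a nonzero one as $x$. The sum of its coefficients is the positive integer $\delta_1(x) + \delta_2(x)$, so $x_v \ge 1/n$ for some $v$. This proves the claim.

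Now repeat the argument of Section~\ref{sec:descent} with these choices, calling a maximal cell bad if it is relevant and its index exceeds $\max(1, \theta_0\, m(a))$. For the matrix \eqref{eq:M}, it gives
\[
m(aM) \le \max(1, \theta_0\, m(a)).
\]
By Theorem~\ref{thm:descent}(a), $m(1,1) \le m(1) \le V$. Since $\theta_0^N V \le e^{-N/(2n)}\, V \le 1$, the coprime pair $(a_1,a_2) := (1,1)M^N$ has $m(a_1,a_2) = 1$. The column sums of $M$ are at most $4d+3$, so $a_1a_2 \le (4d+3)^{2N}$. As before, $m(c) = 1$ for every $c > a_1a_2$.
\end{proof}

\end{document}
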